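\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsthm,mathtools,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\class}[1]{\mathbf{#1}}
\renewcommand{\L}{\class{L}}
\newcommand{\RL}{\class{RL}}
\newcommand{\BPL}{\class{BPL}}
\newcommand{\NL}{\class{NL}}
\newcommand{\NC}{\class{NC}}
\newcommand{\RNC}{\class{RNC}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\tr}{^{\intercal}}
\newcommand{\poly}{\mathrm{poly}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
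\DeclareMathOperator{\im}{im}

\title{Derandomizing Contraction:\\ Minimum Cut in Logarithmic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{titlepage}
\maketitle

\begin{abstract}
We show that a minimum cut of an undirected graph, with edge weights written in binary, can be found exactly by a deterministic algorithm in $O(\log n)$ space. Edge connectivity is therefore complete for $\L$. The problem was known to be in $\NC$ (Karger and Motwani, 1997), and we know of no earlier space bound below $O(\log^2 n)$. The same method finds a minimum-weight cycle in $O(\log n)$ space, and it lists all $k$-cuts within a factor $\alpha$ of the minimum in $O(\alpha k\log n)$ space, which is optimal.

The algorithm is a version of Karger's contraction algorithm that runs on $O(\log n)$ random bits. Its only graph subroutine is undirected connectivity (Reingold, 2008). Its correctness rests on a matrix analogue of the set-isolation technique of Karger and Motwani, applied to a reweighted Laplacian that the algorithm never computes.
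\end{abstract}

\vfill
\end{titlepage}

\section{Introduction}

\subsection{Beyond the RL vs.\ L Problem}

Reingold's theorem~\cite{Rei08} says that deterministic logarithmic space suffices to decide whether two vertices of an undirected graph are connected. Murtagh, Reingold, Sidford and Vadhan~\cite{MRSV17} proposed to extend it to richer graph problems. They showed that undirected Laplacian systems can be approximately solved in space $O(\log n\cdot\log\log n)$, derandomizing a result of Doron, Le Gall and Ta-Shma~\cite{DLT17}. Their long-term target was $\RL=\L$, and a recent preprint of OpenAI~\cite{Ope26} proves that $\L=\RL=\BPL$.

That theorem concerns machines that see each random bit once. Many randomized graph algorithms work differently: they draw a random subgraph and then run a deterministic algorithm on it. A logspace machine cannot store the subgraph, so it must read the same random bits again each time it returns to an edge. This is a stronger kind of access to randomness~\cite{Nis93}, and $\L=\BPL$ does not address it.

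Perhaps the best known algorithm of this kind is Karger's contraction algorithm~\cite{Kar93}. It solves the most basic quantitative form of the connectivity problem, namely \emph{minimum cut}: find a set of edges of least total weight whose removal disconnects the graph.

\subsection{Our Work}

We derandomize the contraction algorithm with a seed of logarithmic length, and conclude that minimum cut is in $\L$. The algorithm is exact and allows exponentially large weights. It does not use $\L=\BPL$.

The neighboring cut problems cannot be in $\L$ unless $\L=\NL$. A directed graph has minimum cut zero exactly when it is not strongly connected, and the minimum cut separating two \emph{given} vertices of an undirected graph is also $\NL$-hard.\footnote{The reduction is standard. For each arc $(u,v)$ of a digraph, create the undirected edges $sv$, $uv$ and $ut$. A set that contains $s$ and not $t$ cuts three of these edges if the arc leaves the set, and one otherwise. So the minimum $s$--$t$ cut equals the number of arcs exactly when $t$ is not reachable from $s$.}

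Laplacians are central to our proof, although they play a different role than in~\cite{MRSV17}. We never solve a linear system. We use a Laplacian to replace exponentially many conditions on a random subgraph by a single condition on a random matrix.

\subsection{Minimum cut algorithms}

The contraction algorithm put minimum cut in $\RNC$, and its extensions list near-minimum cuts and minimum $k$-cuts~\cite{Kar93,KS96}. Karger later gave a randomized algorithm that runs in nearly linear time~\cite{Kar00}. A deterministic algorithm for weighted graphs with nearly linear running time was found only recently~\cite{HLRW24}. In the massively parallel model, the contraction algorithm gives a randomized reduction from minimum cut to connectivity~\cite{NS20}.

The work closest to ours is the $\NC$ algorithm of Karger and Motwani~\cite{KM97}. They combine pairwise independence with expander walks to find a set of edges that avoids a minimum cut and meets each of the other near-minimum cuts, of which there are polynomially many. They then extract the minimum cut with a $(2+\epsilon)$-approximation algorithm that runs for polylogarithmically many adaptive rounds. This gives polylogarithmic space. For polynomially bounded weights, one can also get space $O(\log^2 n)$ by reducing to bipartite matching and applying~\cite{FGT16}. We are not aware of an earlier $o(\log^2 n)$ bound, even for unweighted graphs.

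A second relevant line of work studies edge sampling with limited independence. Doron, Murtagh, Vadhan and Zuckerman~\cite{DMVZ20} analyzed the effective-resistance sampling of Spielman and Srivastava~\cite{SS11} in this setting. Putterman, Vadhan and Zaripov~\cite{PVZ26} showed that sampling at rate $1/2$ with logarithmic independence preserves connectivity when the minimum cut is at least logarithmic, and destroys all cycles when the girth is at least logarithmic. They applied these results to finding matroid bases in parallel. The idea of reweighting a highly connected graph, in the analysis only, so that all its leverage scores are small appears in their work.

\subsection{Main Result}

Throughout, $n$ denotes the bitlength of the input.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given an undirected multigraph with at least two vertices and with positive integer edge weights written in binary, outputs a minimum cut in space $O(\log n)$.
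\end{theorem}

Deciding whether the minimum cut has weight at most a given number is thus $\L$-complete under $\NC^1$ reductions, since the case of weight zero is already $\L$-hard~\cite{CM87}. We prove Theorem~\ref{thm:main} in a more general form. A \emph{$k$-cut} is a partition of the vertices into $k$ nonempty parts, and $\lambda_k$ is the least weight of a $k$-cut.

\begin{theorem}\label{thm:list}
There is a deterministic algorithm that, given a weighted multigraph $G=(V,E,w)$ as above and integers $2\le k\le |V|$ and $\alpha\ge1$, outputs a minimum $k$-cut in space $O(\alpha k\log n)$. If $\lambda_k>0$, it also lists every $k$-cut of weight at most $\alpha\lambda_k$, each exactly once, in the same space.
\end{theorem}

The bound for listing is optimal up to a constant factor. An unweighted cycle on $N$ vertices has $\lambda_k=k$ and at least $\binom{N}{\alpha k}$ $k$-cuts of weight $\alpha k$. When $\alpha k\le N^{0.99}$, producing an output this long takes space $\Omega(\alpha k\log N)$.

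Section~\ref{sec:cor} shows that a minimum-weight cycle can also be found in space $O(\log n)$, and extends Theorem~\ref{thm:list} to hypergraphs of bounded rank. The running times are polynomial for fixed $\alpha$ and $k$, but the exponents are large and we have not tried to reduce them.

\subsection{Techniques}

Consider an unweighted graph with a minimum cut $C$ of size $\lambda>0$. One way to run the contraction algorithm is to perform $T=O(\log n)$ rounds, each of which samples every edge with probability about $1/\lambda$. Call a round \emph{safe} if it samples no edge of $C$. Each round is safe with constant probability, so all rounds are safe with probability $1/\poly(n)$. In that case the sampled edges are likely to form a graph with a constant number of connected components, and one side of $C$ is a union of components. Reingold's algorithm finds the components. It therefore suffices to generate all the samples from one seed of $O(\log n)$ bits.

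There is a natural candidate, which is the kind of generator used in~\cite{KM97}: make each round pairwise independent, and take the seeds of the rounds from a walk on an expander. There are two difficulties in analyzing it.

The first is adaptivity. The usual proof shows that each round reduces the number of \emph{current} components by a constant factor. But the current components depend on the earlier seeds, and given those seeds, the next one has only constantly many possible values. A union bound over cuts is not available either. A generator with $O(\log n)$ seed bits can only make a given bad event polynomially unlikely, and there are exponentially many cuts.

To get around this, we represent each edge $e$ by a positive semidefinite matrix $A_e$, so that a set of edges connects what it should exactly when its matrices have no common kernel. The matrices come from the Laplacian of $G-C$, reweighted so that every edge has small leverage score. They depend on the unknown cut, which is harmless because the generator does not look at them. Let $Q_z$ be the projection onto the common kernel of the matrices sampled with seed $z$. A second moment calculation shows that the average of $Q_z$ over safe seeds has norm bounded away from~$1$. This one matrix inequality takes the place of a statement about every possible set of current components.

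The second difficulty is that we must work inside the event that all rounds are safe, which is itself polynomially unlikely. We compare two rates of decay directly. Suppose that a fraction $s$ of the seeds is safe. The walk stays safe for $T$ steps with probability at least $s^T$. On the other hand, if a common kernel survives, then the product $Q_{z_1}\cdots Q_{z_T}$ has Frobenius norm at least $1$. By lifting the walk to matrix-valued functions, we show that the probability of staying safe \emph{and} leaving a common kernel is at most $d\cdot s\cdot(s/2)^{T-1}$, where $d$ is the dimension. After about $\log d$ steps this is less than $s^T$, so some walk succeeds.

The scalar forms of these two estimates are classical~\cite{AKS87,AFWZ95}. The lifting is related to the one in the matrix expander Chernoff bound of Garg, Lee, Song and Srivastava~\cite{GLSS18}. Since our matrices are projections, we need neither matrix exponentials nor trace inequalities.

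\section{Preliminaries}

\subsection{Graphs and cuts}

Graphs are undirected, may have parallel edges, and have no self loops. Weights $w_e$ are positive integers. We identify the edge set with $[m]$. For any numbers $x_e$ indexed by edges and any set $C$ of edges, we write $x(C)=\sum_{e\in C}x_e$. Logarithms are to base $2$.

An edge \emph{crosses} a partition $\cP$ of the vertices if its ends lie in different parts. The \emph{weight} $w_G(\cP)$ is the total weight of the crossing edges of $G$. The total weight of all edges is less than $2^n$.

\begin{definition}
For $\sigma>0$, a weighted graph is \emph{$\sigma$-strong} if every partition of its vertices into $j$ parts has weight at least $\sigma\cdot(j-1)$, for all $j$.
\end{definition}

A $\sigma$-strong graph is connected, and a single vertex is $\sigma$-strong.

\subsection{Laplacians and leverage scores}

For an edge $e$ with ends $u$ and $v$, let $b_e\in\R^V$ have entry $1$ at $u$, entry $-1$ at $v$, and zeros elsewhere. The vectors $\{b_e: e\in S\}$ span a space of dimension $|V|$ minus the number of components of $(V,S)$.

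Given \emph{conductances} $c_e>0$, the Laplacian is $L=\sum_e c_eb_eb_e\tr$. We write $L^+$ for its Moore--Penrose pseudoinverse and $L^{+/2}$ for the positive semidefinite square root of $L^+$. The \emph{leverage score} of $e$ is $c_e\cdot b_e\tr L^+b_e$. We use Kirchhoff's formula for it (see~\cite[Chapter 4]{LP16}).

\begin{fact}\label{fact:kirchhoff}
In a connected graph, choose a spanning tree $\mathcal T$ with probability proportional to $\prod_{e\in\mathcal T}c_e$. Then $\Pr[e\in\mathcal T]$ equals the leverage score of $e$. In particular, leverage scores are at most $1$.
\end{fact}

\subsection{Projections and expanders}

We write $A\preceq B$ if $B-A$ is positive semidefinite. All projections are orthogonal. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, and $\|\cdot\|_F$ denotes the Frobenius norm. The following elementary facts are proved in Appendix~\ref{app:facts}.

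\begin{proposition}\label{prop:facts}\leavevmode
\begin{enumerate}
\item If $X\succeq0$ and $P$ is the projection onto $\im X$, then $P\succeq 2X-X^2$.
\item If $Q_1,\ldots,Q_b$ are projections and $Q$ is the projection onto $\bigcap_i\im Q_i$, then $\|Qv\|\le\|Q_b\cdots Q_1v\|$ for all $v$.
\item If $K\succeq0$ and $v$ is a unit vector, then $\langle v,K^tv\rangle\ge\langle v,Kv\rangle^t$ for every integer $t\ge1$.
\end{enumerate}
\end{proposition}

We use the Margulis--Gabber--Galil expanders.

\begin{fact}[\cite{GG81}; see {\cite[Theorem 8.2]{HLW06}}]\label{fact:expander}
For every $N$, consider the $8$-regular graph on $\mathbb Z_N^2$ in which $(x,y)$ is adjacent to $(x\pm2y,y)$, $(x\pm(2y+1),y)$, $(x,y\pm2x)$ and $(x,y\pm(2x+1))$. (Self loops are allowed here.) On vectors orthogonal to the all-ones vector, its transition matrix has norm at most $5\sqrt2/8$.
\end{fact}

Note that $(5\sqrt2/8)^8<1/2$.

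\section{Main Theorem and Approach}\label{sec:approach}

Our algorithms all follow from one statement, which does not mention graphs.

\begin{theorem}[Spectral isolation]\label{thm:isolation}
There is a deterministic algorithm that, given rational rates $q_1,\ldots,q_m\in[0,1]$ and integers $a,d\ge1$, outputs a list $\cS(q,a,d)$ of $(2md)^{O(a)}$ subsets of $[m]$, uses space $O(a\cdot\log(nd))$, and has the following guarantee.

Let $C\subseteq[m]$ satisfy $q(C)\le a$. Let $(A_e)_{e\notin C}$ be symmetric operators on a real inner product space of dimension at most $d$, such that
\[
0\preceq A_e\preceq I\quad\text{for all }e\notin C,
\qquad\text{and}\qquad
\sum_{e\notin C}q_eA_e\succeq I .
\]
Then some set $S$ in the list satisfies
\[
S\cap C=\emptyset\qquad\text{and}\qquad\bigcap_{e\in S}\ker A_e=\{0\}.
\]
\end{theorem}

The algorithm is given neither $C$ nor the $A_e$. Dimension zero is allowed, and then the only conclusion is that $S$ avoids $C$. If the $A_e$ are diagonal with entries in $\{0,1\}$, the theorem asks for a set that avoids $C$ and meets each of $d$ other sets of large total rate. That is essentially the set-isolation problem of~\cite{KM97}. The new content is that the matrices need not commute.

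We begin with three normalizations.
\begin{itemize}
\item Since $q(C)\le m$ always holds, the algorithm replaces $a$ by $\min\{a,m\}$.
\item Let $M$ be the least power of two with $M\ge m$. The algorithm rounds each $q_e$ up to a multiple of $1/M$. The rates stay in $[0,1]$, the hypotheses on the $A_e$ still hold, and now $q(C)\le a+1\le2a$.
\item In the analysis, let $B=\sum_{e\notin C}q_eA_e\succeq I$ and replace each $A_e$ by $B^{-1/2}A_eB^{-1/2}$. This does not change which sets have a nonzero common kernel, and the new operators satisfy $0\preceq A_e\preceq B^{-1}\preceq I$.
\end{itemize}
So in Sections~\ref{sec:round} and~\ref{sec:walk} we fix $C$ and the $A_e$ and assume that
\begin{equation}\label{eq:normal}
a\le m,\qquad q(C)\le2a,\qquad 0\preceq A_e\preceq I,\qquad \sum_{e\notin C}q_eA_e=I .
\end{equation}
For a set $R\subseteq[m]$, define
\[
\chi(R)=\begin{cases}1&\text{if }R\cap C=\emptyset,\\0&\text{otherwise,}\end{cases}
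\qquad\qquad
Q(R)=\text{the projection onto }\bigcap_{e\in R\setminus C}\ker A_e .
\]
We are looking for a set $S$ with $\chi(S)=1$ and $Q(S)=0$. Section~\ref{sec:round} constructs one round of sampling, and Section~\ref{sec:walk} repeats it along an expander walk. Section~\ref{sec:cuts} supplies the matrices that we need for cuts.

\section{One round of sampling}\label{sec:round}

Let $\gamma$ be the power of two with $1/(16a)<\gamma\le1/(8a)$. Let $\F$ be the field with $M/\gamma$ elements. We identify $\F$ with the integers $0,\ldots,M/\gamma-1$, so that $[m]\subseteq\F$. For $x,y\in\F$, define
\[
R_{x,y}=\{e\in[m]:\ x\cdot e+y<q_eM\},
\]
where $x\cdot e+y$ is computed in $\F$ and then read as an integer. For uniform $x$ and $y$, the events $e\in R_{x,y}$ are pairwise independent and have probabilities $p_e=\gamma q_e$.

\begin{lemma}\label{lem:pairwise}
Let $R=R_{x,y}$ for uniform $x,y\in\F$, and let $s_0=\E[\chi(R)]$. Then $s_0\ge3/4$ and
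\[
\E\big[\chi(R)\,Q(R)\big]\preceq s_0\cdot\left(1-\frac\gamma4\right)\cdot I .
\]
\end{lemma}

\begin{proof}
Let $N=|R\cap C|$ and $\chi=\chi(R)$. Then $\chi\ge1-N$ and $\E[N]=\gamma\cdot q(C)\le1/4$, so $s_0\ge3/4$.

Let $X=\sum_{e\in R\setminus C}A_e$. The kernel of a sum of positive semidefinite operators is the intersection of their kernels, so $P=I-Q(R)$ is the projection onto $\im X$. Both $X$ and $X^2$ are positive semidefinite, and $1-N\le\chi\le1$. Part 1 of Proposition~\ref{prop:facts} therefore gives
\begin{equation}\label{eq:pointwise}
\chi P\succeq2\chi X-\chi X^2\succeq2X-2NX-X^2 .
\end{equation}
We take the expectation of each term on the right. By~\eqref{eq:normal}, $\E[X]=\gamma I$. Each term in the expansion of $NX$ involves one element of $C$ and one element outside $C$, so pairwise independence gives
\[
\E[NX]=\E[N]\cdot\E[X]\preceq\frac\gamma4\cdot I .
\]
Finally, with all sums ranging over elements outside $C$, and using $A_e^2\preceq A_e$,
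\[
\E[X^2]=\sum_ep_eA_e^2+\sum_{e\ne f}p_ep_fA_eA_f
=\sum_ep_e(1-p_e)A_e^2+(\E[X])^2
\preceq(\gamma+\gamma^2)\cdot I .
\]
Substituting into~\eqref{eq:pointwise} and using $\gamma\le1/8$,
\[
\E[\chi P]\succeq\left(2\gamma-\frac\gamma2-\gamma-\gamma^2\right)I\succeq\frac\gamma4\cdot I .
\]
Hence $\E[\chi\,Q(R)]=s_0I-\E[\chi P]\preceq(s_0-\gamma/4)I\preceq s_0(1-\gamma/4)I$.
\end{proof}

A \emph{round} consists of $b=4/\gamma=O(a)$ independent samples of this kind. Its seed is a tuple $z=(x_1,y_1,\ldots,x_b,y_b)$ in $Z=\F^{2b}$, and it produces the set
\[
R_z=\bigcup_{i=1}^bR_{x_i,y_i}.
\]
We write $\chi_z=\chi(R_z)$ and $Q_z=Q(R_z)$.

\begin{corollary}\label{cor:round}
Let $s=\E_z[\chi_z]$ for uniform $z\in Z$. Then $s\ge2^{-b}$ and $\E_z[\chi_zQ_z]\preceq\frac38\,s\cdot I$.
\end{corollary}

\begin{proof}
Let $\chi_i=\chi(R_{x_i,y_i})$ and $Q_i=Q(R_{x_i,y_i})$. Then $\chi_z=\chi_1\cdots\chi_b$, so $s=s_0^b\ge2^{-b}$. Also $Q_z$ is the projection onto $\bigcap_i\im Q_i$. Lemma~\ref{lem:pairwise} says that for every fixed vector $u$,
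\[
\E\big[\chi_i\|Q_iu\|^2\big]\le s_0(1-\gamma/4)\|u\|^2 .
\]
Fix a vector $v$. We use Part 2 of Proposition~\ref{prop:facts}, and then apply the last inequality for $i=b,b-1,\ldots,1$, each time conditioning on the samples with smaller index:
\[
v\tr\E_z[\chi_zQ_z]\,v=\E_z\big[\chi_z\|Q_zv\|^2\big]
\le\E\big[\chi_1\cdots\chi_b\,\|Q_b\cdots Q_1v\|^2\big]
\le s_0^b\,(1-\gamma/4)^b\,\|v\|^2 .
\]
Since $(1-\gamma/4)^{4/\gamma}\le\exp(-1)<3/8$, the corollary follows.
\end{proof}

\section{Derandomized Repetition}\label{sec:walk}

The size of $Z$ is the square of a power of two, so we can identify $Z$ with the vertex set of an expander from Fact~\ref{fact:expander}. Let $W$ be the transition matrix for $h=8(b+3)$ steps on this expander. Let $J$ be the matrix with every entry equal to $1/|Z|$. Since $h$ is even, the eigenvalues of $W$ on vectors orthogonal to the all-ones vector lie in $[0,2^{-(b+3)}]$. By Corollary~\ref{cor:round},
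\begin{equation}\label{eq:W}
0\preceq J\preceq W\qquad\text{and}\qquad\|W-J\|\le s/8 .
\end{equation}

Let $T=\lceil\log d\rceil+2$. Choose $z_1\in Z$ uniformly, and obtain each of $z_2,\ldots,z_T$ from its predecessor by a step of $W$. Our random set is
\[
S=R_{z_1}\cup\cdots\cup R_{z_T}.
\]
The list $\cS(q,a,d)$ consists of these sets, one for each starting vertex and each sequence of $h(T-1)$ edge labels.

We first bound from below the probability that $S$ avoids $C$.

\begin{lemma}\label{lem:safe}
$\Pr[\chi(S)=1]\ge s^T$.
\end{lemma}

\begin{proof}
Give $\R^Z$ the inner product $\langle f,g\rangle=\E_z[f(z)g(z)]$. Let $f(z)=\chi_z$, and let $D$ be the operator of pointwise multiplication by $f$. Then $\langle f,f\rangle=s$, and
\[
\Pr[\chi(S)=1]=\E[\chi_{z_1}\cdots\chi_{z_T}]=\langle f,(DWD)^{T-1}f\rangle .
\]
By~\eqref{eq:W}, the operator $DWD$ is positive semidefinite, and
\[
\langle f,DWDf\rangle=\langle f,Wf\rangle\ge\langle f,Jf\rangle=s^2 .
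\]
Part 3 of Proposition~\ref{prop:facts}, applied to the unit vector $f/\sqrt s$, shows that the probability is at least $s\cdot s^{T-1}$.
\end{proof}

Next we show that the probability of avoiding $C$ while leaving a common kernel decays at a strictly faster rate.

\begin{lemma}\label{lem:kernel}
$\Pr[\chi(S)=1\text{ and }Q(S)\ne0]\le d\cdot s\cdot(s/2)^{T-1}$.
\end{lemma}

\begin{proof}
Suppose that $Q(S)\ne0$, and let $v$ be a unit vector in its image. Every $Q_{z_t}$ fixes $v$, so $\|Q_{z_1}\cdots Q_{z_T}\|_F\ge1$. The probability in question is therefore at most
\[
\beta=\E\Big[\chi_{z_1}\cdots\chi_{z_T}\cdot\|Q_{z_1}\cdots Q_{z_T}\|_F^2\Big].
\]

Consider the space of functions $Y$ from $Z$ to square matrices of the same dimension as the $A_e$, with inner product
\[
\langle Y,Y'\rangle=\E_z\big[\Tr\big(Y(z)\tr\,Y'(z)\big)\big].
\]
The matrices $W$ and $J$ act on this space by averaging over the argument; for instance, $(WY)(z)=\sum_{z'}W_{zz'}Y(z')$. They act on each matrix entry separately, so $\|W-J\|\le s/8$ still holds. Moreover, $J$ is the projection onto the constant functions. Define another operator $\Pi$ by
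\[
(\Pi Y)(z)=\chi_z\cdot Q_z\,Y(z)\,Q_z .
\]
It is self-adjoint and idempotent, so it is also a projection.

Let $Y_0$ be the constant function with value $I$. Expanding the definitions,
\begin{align*}
\big\langle\Pi Y_0,\ (\Pi W\Pi)^{T-1}\,\Pi Y_0\big\rangle
&=\big\langle Y_0,\ (\Pi W)^{T-1}\,\Pi Y_0\big\rangle\\
&=\E\Big[\chi_{z_1}\cdots\chi_{z_T}\cdot\Tr\big(Q_{z_1}\cdots Q_{z_T}\cdot Q_{z_T}\cdots Q_{z_1}\big)\Big]\\
&=\beta .
\end{align*}
Thus $\beta\le\|\Pi Y_0\|^2\cdot\|\Pi W\Pi\|^{T-1}$. The first factor is $\E_z[\chi_z\Tr Q_z]\le d\cdot s$. It remains to prove that $\|\Pi W\Pi\|\le s/2$.

For a constant function with value $Y$, Corollary~\ref{cor:round} gives
\[
\|\Pi Y\|^2=\E_z\big[\chi_z\|Q_zYQ_z\|_F^2\big]
\le\E_z\big[\chi_z\|Q_zY\|_F^2\big]
=\Tr\Big(Y\tr\,\E_z[\chi_zQ_z]\,Y\Big)
\le\frac38\,s\cdot\|Y\|_F^2 .
\]
So $\|\Pi J\|^2\le3s/8$. Since $\Pi J\Pi=(\Pi J)(\Pi J)^*$, we conclude that
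\[
\|\Pi W\Pi\|\le\|\Pi J\Pi\|+\|W-J\|\le\frac{3s}8+\frac s8=\frac s2 .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:success}
With probability at least $s^T/2>0$, the set $S$ avoids $C$ and satisfies $\bigcap_{e\in S}\ker A_e=\{0\}$.
\end{corollary}

\begin{proof}
We have $2^{T-1}\ge2d$, so the bound in Lemma~\ref{lem:kernel} is at most $s^T/2$. Subtract it from the bound in Lemma~\ref{lem:safe}.
\end{proof}

This is the guarantee claimed in Theorem~\ref{thm:isolation}. The size of the list and the space needed to produce it are treated in Section~\ref{sec:space}.

\section{From cuts to matrices}\label{sec:cuts}

To apply Theorem~\ref{thm:isolation} to a light cut, we need two things. After the edges of the cut are removed, the graph should consist of a few strong pieces. Within each piece, the edges should have matrices of the required kind. The first step follows the usual analysis of contraction and of sampling in matroids~\cite{KS96,Kar98}.

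\begin{lemma}\label{lem:decompose}
For every weighted graph $H$ and every $\sigma>0$, there is a partition $\cP$ of the vertices such that every part induces a $\sigma$-strong subgraph of $H$, and $w_H(\cP)\le\sigma\cdot(|\cP|-1)$.
\end{lemma}

\begin{proof}
Choose $\cP$ to maximize $\sigma\cdot|\cP|-w_H(\cP)$. Comparing it with the partition that has one part gives the stated inequality. If some part could be split into $j$ pieces by cutting edges of weight less than $\sigma\cdot(j-1)$, that split would increase the objective.
\end{proof}

\begin{lemma}\label{lem:manyparts}
If $\cP$ is a partition of the vertices of $G$ into $N\ge k$ parts, then $w_G(\cP)\ge N\lambda_k/(2k)$.
\end{lemma}

\begin{proof}
The boundaries of the $N$ parts have total weight $2w_G(\cP)$. So the $k-1$ lightest boundaries have total weight at most $2k\cdot w_G(\cP)/N$. Those $k-1$ parts, together with the union of the remaining parts, form a $k$-cut of at most this weight.
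\end{proof}

A strong graph can contain an edge of small weight whose leverage score is close to $1$ when the weights are used as conductances. The next lemma says that other conductances avoid this. It can be derived from tree packing and the maximum entropy distributions of~\cite{AGMOS10}, and a statement of this kind is used in~\cite{PVZ26}. We give a direct proof.

\begin{lemma}\label{lem:reweight}
Every $\sigma$-strong graph has conductances $c_e>0$ under which each edge $e$ has leverage score at most $\min\{1,2w_e/\sigma\}$.
\end{lemma}

\begin{proof}
For a nonnegative vector $y$ indexed by the edges, let
\[
\Phi(y)=\ln\Big(\sum_{\mathcal T}\exp(-y(\mathcal T))\Big)+\frac2\sigma\sum_ew_ey_e ,
\]
where $\mathcal T$ ranges over the spanning trees. We claim that $\Phi$ attains its minimum on the nonnegative orthant.

Fix $y$, and let $\mathcal T^*$ be a spanning tree that minimizes $y(\mathcal T^*)$. For $\theta\ge0$, let $\kappa(\theta)$ be the number of components of the spanning subgraph formed by the edges with $y_e\le\theta$. By the correctness of Kruskal's algorithm, $\mathcal T^*$ has exactly $\kappa(\theta)-1$ edges with $y_e>\theta$. Every edge between two of these components has $y_e>\theta$, so strength gives
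\[
\sigma\cdot(\kappa(\theta)-1)\le w(\{e:y_e>\theta\}).
\]
Integrating over $\theta$ yields $\sigma\cdot y(\mathcal T^*)\le\sum_ew_ey_e$. Therefore
\[
\Phi(y)\ge-y(\mathcal T^*)+\frac2\sigma\sum_ew_ey_e\ge\frac1\sigma\sum_ew_ey_e .
\]
The right side tends to infinity with $\|y\|$, and $\Phi$ is continuous, which proves the claim.

Let $y$ be a minimizer, and set $c_e=\exp(-y_e)$. Any coordinate of $y$ can be increased without leaving the orthant, so
\[
0\le\frac{\partial\Phi}{\partial y_e}(y)=\frac{2w_e}\sigma-\Pr[e\in\mathcal T],
\]
where $\mathcal T$ is chosen with probability proportional to $\prod_{f\in\mathcal T}c_f$. Now apply Fact~\ref{fact:kirchhoff}.
\end{proof}

We can now state the derandomized contraction algorithm. The list in the next proposition depends on the edge weights and on the number of vertices, but not on which vertices the edges join.

\begin{proposition}\label{prop:contract}
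Let $G=(V,E,w)$ be a weighted graph, let $\Lambda\le\lambda_k<2\Lambda$, and set
\begin{equation}\label{eq:rates}
q_e=\min\{1,\ 8k\cdot w_e/\Lambda\}.
\end{equation}
For every $k$-cut of weight at most $\alpha\lambda_k$, there is a set $S$ in $\cS(q,16\alpha k,|V|)$ such that the graph $(V,S)$ has at most $4\alpha k$ components, each contained in one part of the $k$-cut.
\end{proposition}

\begin{proof}
Let $C$ be the set of edges that cross the $k$-cut. Then $q(C)\le8k\cdot\alpha\lambda_k/\Lambda\le16\alpha k$.

Apply Lemma~\ref{lem:decompose} to $G-C$ with $\sigma=\Lambda/(4k)$, and let $\cP$ be the resulting partition. We claim that its number of parts $N$ is at most $4\alpha k$. This is clear if $N<k$. Otherwise, Lemma~\ref{lem:manyparts} gives
\[
\frac{N\lambda_k}{2k}\le w_G(\cP)\le w(C)+w_{G-C}(\cP)\le\alpha\lambda_k+\frac{N\lambda_k}{4k},
\]
and the claim follows.

Let $E'$ be the set of edges of $G-C$ that have both ends in the same part of $\cP$. Assign conductances to $E'$ by applying Lemma~\ref{lem:reweight} to each part, and let $L=\sum_{e\in E'}c_eb_eb_e\tr$. This matrix is block diagonal, with one block for each part, so leverage scores computed from $L$ agree with those computed within the parts. The space $U=\im L$ has dimension $|V|-N$. For $e\in E'$, define $u_e=\sqrt{c_e}\,L^{+/2}b_e\in U$. Then
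\begin{equation}\label{eq:frame}
\sum_{e\in E'}u_eu_e\tr=I\ \text{ on }U,
\qquad\text{and}\qquad
\|u_e\|^2=c_e\,b_e\tr L^+b_e\le\min\{1,2w_e/\sigma\}.
\end{equation}
The last quantity equals $q_e$. Define operators on $U$ by $A_e=u_eu_e\tr/q_e$ for $e\in E'$, and by $A_e=0$ for the other edges outside $C$. By~\eqref{eq:frame}, we have $0\preceq A_e\preceq I$ and $\sum_{e\notin C}q_eA_e=I$.

Theorem~\ref{thm:isolation} now gives a set $S$ in the list that avoids $C$, and for which no nonzero vector of $U$ is orthogonal to all of $\{u_e:e\in S\cap E'\}$. These vectors therefore span $U$. Since $L^{+/2}$ is invertible on $U$, so do the vectors $\{b_e:e\in S\cap E'\}$. Hence $(V,S\cap E')$ has exactly $N$ components, and $(V,S)$ has at most $N$. No edge of $S$ crosses the $k$-cut, so each component lies within one of its parts.
\end{proof}

\section{Space complexity}\label{sec:space}

\subsection{Model of space bounded computation}

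Only the work tapes count toward space. The input can be read but not changed, and the output can be written but not read. When one algorithm takes the output of another as its input, it recomputes each bit on demand, so the space bounds add, together with a pointer into the intermediate string.

We rely on two known results. First, one can decide in logarithmic space whether two vertices of an undirected graph are connected~\cite{Rei08}. It follows that in logarithmic space we can count the components of a graph, order them by their least vertices, and find the position in this order of the component that contains a given vertex. Second, iterated addition, multiplication and comparison of binary integers are in logarithmic space (see~\cite{HAB02}). We can thus add and compare edge weights without ever storing them.

\subsection{Generating the list}

\begin{proof}[Proof of Theorem~\ref{thm:isolation}]
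The guarantee is Corollary~\ref{cor:success}, together with the normalizations of Section~\ref{sec:approach}. An entry of the list is specified by a starting vertex in $Z$ and by $h(T-1)$ edge labels of $3$ bits each. We have $b=O(a)$, $h=O(a)$ and $|\F|=M/\gamma\le32am\le32m^2$. The number of bits is therefore
\[
2b\log|\F|+3h(T-1)=O\big(a\cdot\log(2md)\big),
\]
which gives the bound on the size of the list.

The algorithm runs through all such strings. To decide whether $e\in S$, it follows the walk, keeping only the current vertex and a step counter. Each step consists of modular additions of numbers with $O(a\log(2m))$ bits. At each of $z_1,\ldots,z_T$, and for each $i\le b$, it tests whether $x_i\cdot e+y_i<q_eM$. Arithmetic in $\F$ takes space $O(\log|\F|)$, including an exhaustive search for an irreducible polynomial. The rounded threshold $q_eM$ is an integer between $0$ and $M$, and it can be found in space $O(\log n)$ by trying each value. The total is $O(a\cdot\log(nd))$.
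\end{proof}

\section{Proof of main result}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:list}]
Theorem~\ref{thm:main} is the case $k=2$, $\alpha=1$ of Theorem~\ref{thm:list}, so we prove the latter.

The algorithm first counts the components of $G$. If there are at least $k$, then $\lambda_k=0$, and it outputs the first $k-1$ components and the union of the rest. Otherwise $1\le\lambda_k<2^n$. In this case, define a \emph{candidate} to consist of
\begin{enumerate}
\item an integer $j\in\{0,\ldots,n\}$, which determines $\Lambda=2^j$ and the rates $q$ in~\eqref{eq:rates};
\item the index of a set $S$ in $\cS(q,16\alpha k,|V|)$ such that $(V,S)$ has at most $4\alpha k$ components; and
\item a map from these components onto $[k]$.
\end{enumerate}
A candidate assigns a label in $[k]$ to each vertex, and so describes a $k$-cut.

The list of rates has bitlength $\poly(n)$, and its bits can be computed in logarithmic space. By Theorem~\ref{thm:isolation}, a candidate can be written with $O(\alpha k\log n)$ bits, and membership in its set $S$ can be tested in space $O(\alpha k\log n)$. Running Reingold's algorithm on $(V,S)$, we can in the same space check that a string is a candidate and compute the label of any vertex. Consequently, given two candidates, we can compare the weight of one with the weight of the other, or with $\alpha$ times that weight. We can also test whether they describe the same partition, by examining all pairs of vertices.

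One value of $j$ satisfies $2^j\le\lambda_k<2^{j+1}$. By Proposition~\ref{prop:contract}, every $k$-cut of weight at most $\alpha\lambda_k$ is described by a candidate with this value of $j$. All other candidates also describe genuine $k$-cuts, so the lightest candidate has weight exactly $\lambda_k$.

The algorithm scans all candidates and keeps the lightest one seen so far. This finds a minimum $k$-cut. To produce the list, it scans the candidates again. It outputs the cut of a candidate if its weight is at most $\alpha$ times that of the stored minimum, and no earlier candidate describes the same partition. At most three candidates are stored at any time, so the space used is $O(\alpha k\log n)$.
\end{proof}

\section{Corollaries}\label{sec:cor}

Since all light cuts can be listed, many questions about them reduce to a scan of the list.

\begin{corollary}
Let $G$ be a connected weighted graph with minimum cut $\lambda$. In space $O(\log n)$, one can count the minimum cuts of $G$, find the edges that belong to some minimum cut, and decide whether two given vertices are separated by some minimum cut. A minimum $s$--$t$ cut can be found in space $O((\lambda_{st}/\lambda)\cdot\log n)$, where $\lambda_{st}$ is its weight.
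\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:list} with $k=2$ and $\alpha=1$ for the first three tasks. For the last, try $\alpha=1,2,4,\ldots$ until the list contains a cut that separates $s$ from $t$, and output the lightest such cut.
\end{proof}

\subsection{Minimum-weight cycles}

Finding the shortest cycle through a given edge is $\NL$-hard, because undirected distance is~\cite{Tan07}. As with cuts, the global problem turns out to be easier. Only the diagonal case of Theorem~\ref{thm:isolation} is needed. The counting step is the standard one for bounding the number of short cycles (see, for example,~\cite{FGT16}).

\begin{corollary}
There is a deterministic algorithm that, given a multigraph with positive integer weights written in binary, outputs a cycle of minimum weight, or reports that there is no cycle, in space $O(\log n)$.
\end{corollary}

\begin{proof}
Suppose that there is a cycle. Let $C$ be one of minimum weight $g$, and let $\Lambda$ be the power of two with $\Lambda\le g<2\Lambda$. Define a \emph{stub} to be a walk that repeats no edge, uses no edge of $C$, and has weight at least $g/2$, but has weight less than $g/2$ without its last edge.

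There are at most $2m|V|$ stubs. Indeed, a stub without its last edge is too light to contain a cycle, so it is a path of weight less than $g/2$. Such a path is determined by its ends, since the union of two different ones would contain a cycle of weight less than $g$. So a stub is determined by its first vertex, its last edge, and the direction in which it traverses that edge.

Every cycle $C'\ne C$ contains a stub. This is clear if $C'$ shares no edge with $C$. Otherwise $C'$ has at least two vertices on $C$, and it has an edge outside $C$. Follow $C'$ in both directions from this edge until reaching vertices of $C$. This gives a path that uses no edge of $C$ and meets $C$ exactly in its two distinct ends. Together with the lighter arc of $C$ between those ends, which has weight at most $g/2$, the path forms a cycle. So the path has weight at least $g/2$, and one of its prefixes is a stub.

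Let $q_e=\min\{1,2w_e/\Lambda\}$. Then $q(C)\le4$, and the edges of each stub have total rate at least $1$. For $e\notin C$, let $A_e$ be the diagonal matrix, indexed by stubs, that has a $1$ for each stub containing $e$ and zeros elsewhere. By Theorem~\ref{thm:isolation}, some set $S$ in $\cS(q,4,2m|V|)$ avoids $C$ and meets every stub. Then $C$ is the only cycle of $G-S$.

The algorithm tries each $\Lambda\in\{2^0,\ldots,2^n\}$ and each set $S$ in the corresponding list. It uses Reingold's algorithm to find the set of edges of $G-S$ that are not bridges. Whenever this set is nonempty, it contains a cycle. Its weight is then at least $g$, with equality exactly when it is a minimum-weight cycle. We have shown that equality occurs, so the algorithm outputs the lightest nonempty set that it finds. If all the sets are empty, $G$ has no cycle.
\end{proof}

\subsection{Hypergraphs}

In a hypergraph, the weight of a $k$-cut is the total weight of the hyperedges that meet at least two parts.

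\begin{corollary}
Theorem~\ref{thm:list} holds for weighted hypergraphs in which every hyperedge has at most $r$ vertices, with space bound $O(\alpha kr^2\log n)$.
\end{corollary}

\begin{proof}
We adapt Proposition~\ref{prop:contract}. Let $\Lambda\le\lambda_k<2\Lambda$, and set
\[
\sigma=\frac{\Lambda}{2rk},\qquad q_e=\min\left\{1,\frac{2r\cdot w_e}{\sigma}\right\}.
\]
Let $C$ be the set of hyperedges that cross a $k$-cut of weight at most $\alpha\lambda_k$. Then $q(C)\le8\alpha kr^2$.

Form a graph $H$ by replacing each hyperedge $e\notin C$ with a path through its vertices, where each edge of the path has weight $w_e$. Apply Lemma~\ref{lem:decompose} to $H$, and let $N$ be the number of parts. The hyperedges that cross this partition have total weight at most $\alpha\lambda_k+\sigma N$. A hyperedge lies in the boundary of at most $r$ parts. So if $N\ge k$, the proof of Lemma~\ref{lem:manyparts} shows that the same total is at least $N\lambda_k/(rk)$. Hence $N\le2\alpha kr$.

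Define the space $U$, and vectors $u_f$ for the edges $f$ of $H$ that lie within parts, as in~\eqref{eq:frame}. For $e\notin C$, let $B_e$ be the sum of $u_fu_f\tr$ over those of these edges that are on the path of $e$. Then $\sum_{e\notin C}B_e=I$ and $\Tr B_e\le2r\cdot w_e/\sigma$, so $0\preceq B_e\preceq q_eI$. Apply Theorem~\ref{thm:isolation} with $A_e=B_e/q_e$ and $a=8\alpha kr^2$. We obtain a set $S$ of hyperedges that avoids $C$ and leaves at most $N$ components. The enumeration of candidates is the same as before.
\end{proof}

This bound grows with $r$, and we do not know whether minimum cut is in $\L$ for hypergraphs of unbounded rank.

\appendix
\section{Proof of Proposition~\ref{prop:facts}}\label{app:facts}

\begin{enumerate}
\item The matrices $X$ and $P$ have a common orthonormal basis of eigenvectors. On an eigenvector of $X$ with eigenvalue $0$, both $P$ and $2X-X^2$ vanish. On one with eigenvalue $x>0$, their eigenvalues are $1$ and $2x-x^2\le1$.
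\item Since $\im Q\subseteq\im Q_i$, we have $QQ_i=Q$ for each $i$. So $Qv=Q\,Q_b\cdots Q_1v$, and $\|Q\|\le1$.
\item Expand $v$ in an orthonormal eigenbasis of $K$. The squared coefficients form a probability distribution on the eigenvalues, which are nonnegative. The claim is Jensen's inequality for $x\mapsto x^t$.
\end{enumerate}

\end{document}
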